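\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{conjecture*}{Conjecture}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\CO}{\mathcal O}
\newcommand{\MI}{\mathcal{MI}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\End}{\mathcal End}

\title{Irreducible components of instanton moduli spaces\\ on the Fano threefolds $Y_5$, $Y_4$ and $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the moduli space of rank $2$ instanton bundles of large charge $n$ on the quintic del Pezzo threefold $Y_5$, on any smooth intersection of two quadrics $Y_4\subset\PP^5$, and on $\PP^3$.

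In each case we prove that it has at least $c\sqrt n$ irreducible components of pairwise different dimensions, for a constant $c>0$. These dimensions reach the order $n^{3/2}$, with gaps of size $O(n)$ along the way, while the expected dimension is linear in $n$. This disproves the conjectured irreducibility on $Y_5$ and $Y_4$. On $\PP^3$ it contradicts published statements on irreducibility and dimension.
\end{abstract}

\tableofcontents

\section*{Introduction}

The purpose of this paper is to show that moduli spaces of instantons have many irreducible components once the charge is large. We write $Y_5$ for the smooth three-dimensional linear section of $\mathrm{Gr}(2,5)$, and $Y_4$ for an arbitrary smooth intersection of two quadrics in $\PP^5$.

\begin{definition*}[\cite{Fae,Kuz}]
Let $X$ be a Fano threefold of Picard number $1$ with $\omega_X=\CO_X(-2q)$. An instanton of charge $n$ on $X$ is a $\mu$-stable bundle $E$ of rank $2$ with $c_1(E)=0$, $c_2(E)\cdot\CO_X(1)=n$ and $H^1(E(-q))=0$. The moduli space of these bundles is denoted by $\MI_n(X)$.
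\end{definition*}

Faenzi \cite{Fae} constructed a generically smooth component of $\MI_n(X)$ of the expected dimension, which is $8n-3$ on $\PP^3$ and $4n-3$ in index $2$. For $X=Y_5$, he and Kuznetsov \cite{Kuz} described the whole space through nets of quadrics. Sanna \cite{San} then worked out the geometry of $\MI_2(Y_5)$ and $\MI_3(Y_5)$, both of which are smooth and irreducible. The same two properties hold on $\PP^3$ for $n\le5$ (see \cite{CTT}). The following expectation is put forward in the introduction of \cite{Fae}.

\begin{conjecture*}
If $X$ is general in its deformation family, then $\MI_n(X)$ is smooth and irreducible.
\end{conjecture*}

Since $Y_5$ is rigid, the conjecture applies to it. Faenzi also reports an argument outlined by Langer which suggests that the quadric threefold, where instantons have odd determinant, is an exception. The number and the dimensions of the components are listed as unknown in \cite{CF}. Kuznetsov's conjecture on jumping lines was recently disproved on $Y_5$ by Sun \cite{Sun}, but the bundles found there are unobstructed. Our main result is the following.

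\begin{theorem*}[\ref{thm:main}]
Let $X$ be $Y_5$, $Y_4$ or $\PP^3$. There is a constant $C$ such that, for every $n\ge144$ and every integer $N$ with $0\le N\le\lfloor\sqrt n/12\rfloor^3$, the space $\MI_n(X)$ has an irreducible component $\mathcal M$ with
\[
|\dim\mathcal M-N|\le Cn .
\]
\end{theorem*}

\begin{corollary*}[\ref{cor:main}]
There is $c>0$ such that, for all large $n$, the space $\MI_n(X)$ has at least $c\sqrt n$ irreducible components whose dimensions are pairwise different and larger than expected.
\end{corollary*}

For $X=\PP^3$ this is incompatible with the irreducibility asserted in \cite{Tik1,Tik2}, and with the assertion in \cite{JV} that the dimension is always $8n-3$. We have not located the step which fails in those papers. Section \ref{sec:example} gives a numerical instance of the discrepancy and lists the statements on which it rests.

The proof begins on $P=\PP^1\times\PP^1\times\PP^1$. In section \ref{sec:monads} we write down a monad on $P$ depending on three degrees $a_1,a_2,a_3$. One of its entries is an \emph{arbitrary} form of tridegree $(a_1,a_2,a_3)$, and yet its cohomology bundle satisfies the instanton vanishing. Thus the number of parameters is cubic in the $a_i$, while $c_2$ is quadratic.

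A large family yields only one large component. To find many, we study in section \ref{sec:dimension} the local dimension $\delta(a_1,a_2,a_3)$ of the stack of bundles at a general member of the family. We do not compute it. Instead we degenerate one factor of $P$ to a nodal curve and show that it cannot grow in large steps.

\begin{theorem*}[\ref{thm:values}]
Every integer between $0$ and $m^3$ is within $O(m^2)$ of one of the numbers $\delta(a,m,m)$, where $1\le a\le m$.
\end{theorem*}

In section \ref{sec:instantons} we carry these bundles to $\PP^3$, and from there to $Y_5$ and $Y_4$, by elementary transformations on blow-ups of curves. The necessary tools are set up in sections \ref{sec:prelim} and \ref{sec:setting}. This process preserves the instanton vanishing, reaches every large charge $n$, and changes local dimensions by $O(n)$.

The use of monads with free polynomial entries goes back to Ein's generalized null correlation bundles \cite{Ein}, on which our monad is modelled. Ein proved that the moduli spaces of \emph{all} stable rank $2$ bundles on $\PP^3$ have unboundedly many components, but the bundles producing this growth are not instantons. Infinite series of components of moduli of semistable sheaves on $Y_4$ and $Y_5$ are constructed in \cite{TV}. Instantons on $P$ were introduced in \cite{AM}. The elementary transformations and the birational maps that we use are classical.

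Our argument relies on the rationality of $X$, and says nothing about del Pezzo threefolds of degree at most $3$. It also does not describe the general bundle of the components that it produces.

\section{Preliminary facts}\label{sec:prelim}

The base field is $\CC$. The letter $C$ denotes a positive absolute constant, which may change from one formula to the next. A sheaf is \emph{acyclic} if all of its cohomology vanishes. If a bundle restricts to a line as $\CO(j)\oplus\CO(-j)$ with $j\ge0$, we call $j$ its \emph{order of jump} on that line.

\subsection{Local dimension}

For a projective scheme $X$, let $\Bun(X)$ be the stack of rank $2$ vector bundles on $X$. It is algebraic and locally of finite type. We set
\[
\delta(E)=\dim_{[E]}\Bun(X).
\]
This number does not change when $E$ is twisted by a line bundle, and $\delta(E)\le h^1(\End E)$. We will use three standard facts.

\begin{itemize}
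\item[(D1)] If $\mathcal X\to B$ is flat and projective and $\mathcal E$ is a rank $2$ bundle on $\mathcal X$, then $b\mapsto\delta(\mathcal E_b)$ is upper semicontinuous. This is Chevalley's theorem on fibre dimension, applied to a smooth atlas of the relative stack of bundles.
\item[(D2)] For a representable morphism, the local dimension of the source is at most the local dimension of the target plus that of the fibre.
\item[(D3)] Instantons of charge $n$ form an open substack of $\Bun(X)$, which is a $\mathbb G_m$-gerbe over $\MI_n(X)$. Hence $\delta(E)+1$ is the largest dimension of a component of $\MI_n(X)$ through $[E]$.
\end{itemize}

\subsection{Bundles on the blow-up of a curve}

\begin{definition}
A \emph{theta-bundle} on a smooth projective threefold $X$ is an acyclic bundle $F$ of rank $2$ with $\det F\cong\omega_X$.
\end{definition}

By Serre duality, a stable bundle $E$ is an instanton if and only if $E(-q)$ is a theta-bundle. For any rank $2$ bundle we put $\Delta(F)=c_2(F)-\frac14c_1(F)^2$. We regard this as a numerical curve class; it is invariant under twists.

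Let $p:Z\to X$ be the blow-up of a smooth curve $\Gamma$ with connected components $\Gamma_j$. Let $D=\sum D_j$ be the exceptional divisor, and let $f_j$ be a fibre of $D_j\to\Gamma_j$. Given a rank $2$ bundle $F$ on $X$ and a line subbundle $\Lambda\subset F|_\Gamma$ with quotient $Q$, define
\[
F^\Lambda=\ker\big(p^*F\to p^*Q\big)\otimes\CO(D),\qquad e_j=\deg(\Lambda^*\otimes Q)|_{\Gamma_j}.
\]
Here $p^*Q$ is a line bundle on $D$, so $F^\Lambda$ is locally free. There is an exact sequence
\begin{equation}\label{eq:hecke}
0\to p^*F\to F^\Lambda\to p^*\Lambda\otimes\CO_D(D)\to0 .
\end{equation}
We say that a bundle on $Z$ is \emph{$p$-balanced} if it restricts to $\CO\oplus\CO(-1)$ on every fibre of $D\to\Gamma$.

\begin{proposition}\label{prop:hecke}
The map $(F,\Lambda)\mapsto F^\Lambda$ identifies the stack of pairs $(F,\Lambda)$ with the open substack of $p$-balanced bundles in $\Bun(Z)$. Moreover:
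\begin{enumerate}
\item $Rp_*F^\Lambda=F$, and $F^\Lambda$ is a theta-bundle if and only if $F$ is one;
\item $\Delta(F^\Lambda)=p^*\Delta(F)+\frac12\sum e_jf_j-\frac14D^2$;
\item $\delta(F)+\chi(\Lambda^*\otimes Q)\le\delta(F^\Lambda)\le\delta(F)+h^0(\Lambda^*\otimes Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The restriction $F^\Lambda|_D$ is an extension of $p^*\Lambda\otimes\CO_D(D)$ by $p^*Q$. These have degrees $-1$ and $0$ on the fibres, so $F^\Lambda$ is $p$-balanced.

Conversely, let $G$ be $p$-balanced. Then $G|_D$ has a canonical line subbundle $G_0$ of degree $0$ on the fibres, with quotient $G_{-1}$ of degree $-1$. The bundle $G'=\ker(G\to G_{-1})$ satisfies
\[
0\to G_{-1}(-D)\to G'|_D\to G_0\to0,
\]
so it is trivial on each fibre. The conormal bundle of a fibre is $\CO\oplus\CO(1)$, so a trivialization extends to all of its infinitesimal neighbourhoods. By the theorem on formal functions, $G'=p^*F$ for a vector bundle $F$ (see also \cite{Ish}). The subbundle $G_{-1}(-D)$ descends to a subbundle $\Lambda\subset F|_\Gamma$, and $G=F^\Lambda$. The higher direct images of the sheaves involved vanish, so both constructions apply to families and commute with base change.

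Statement (1) follows from \eqref{eq:hecke} and $\omega_Z=p^*\omega_X(D)$. Statement (2) follows by taking Chern classes in \eqref{eq:hecke}.

For (3), the stack of pairs is open in a relative Quot scheme over $\Bun(X)$. Its relative tangent and obstruction spaces are $H^0$ and $H^1$ of $\Lambda^*\otimes Q$. Hence it is formally locally cut out by $h^1$ equations in a space which is smooth of relative dimension $h^0$ over $\Bun(X)$. This gives both inequalities.
\end{proof}

\subsection{Line subbundles on a curve}

The next lemma provides enough choices of $\Lambda$.

\begin{lemma}\label{lem:sub}
Let $\Gamma$ be a smooth connected projective curve of genus $\gamma$. Let $E$ be a rank $2$ bundle on $\Gamma$ which is the cohomology of a monad $W^*\to B\to W$, where $B$ is a sum of line bundles and $\deg B=0$. Let $b$ be the sum of $\deg W$ and of the positive degrees of the summands of $B$.

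If $L$ is a line bundle of degree $k\ge b+2\gamma+2$, then $H^0(E\otimes L)\to H^0(E\otimes L|_\Xi)$ is surjective for every effective divisor $\Xi$ of degree at most $3$. In particular, a general section of $E\otimes L$ defines a line subbundle of $E$ of degree $-k$.
\end{lemma}

\begin{proof}
The bundle $K=\ker(B\to W)$ has degree $-\deg W$, and any subsheaf of $B$ has degree at most $b-\deg W$. So every line bundle quotient of $K$, and hence of $E$, has degree at least $-b$. Since $\omega_\Gamma\otimes L^*(\Xi)$ has degree less than $-b$, it receives no nonzero map from $E$. Serre duality gives $H^1(E\otimes L(-\Xi))=0$. Finally, a general section of a globally generated rank $2$ bundle on a curve has no zeros.
\end{proof}

\subsection{Theta-bundles on $\PP^3$}

\begin{lemma}\label{lem:stable}
Let $E(-2)$ be a theta-bundle on $\PP^3$ with $c_2(E)>0$. Then $E$ is an instanton, and the zero locus of any nonzero section of $E(1)$ is supported on a union of lines.
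\end{lemma}

\begin{proof}
Let $j$ be minimal with $H^0(E(j))\ne0$. If $j>1$ there is nothing to prove, so assume $j\le1$. A nonzero section of $E(j)$ vanishes on a curve $R$ of degree $c_2(E)+j^2>0$. The sequence
\[
0\to\CO(-j-2)\to E(-2)\to I_R(j-2)\to0
\]
gives $H^1(\CO_R(j-2))=H^2(I_R(j-2))=H^3(\CO(-j-2))=0$. Thus $\CO_{R_0}(j-2)$ is acyclic for each integral curve $R_0\subset R$, which means that $(j-2)\deg R_0+1-p_a(R_0)=0$. This forces $j=1$ and $\deg R_0=1$.
\end{proof}

\section{The setting}\label{sec:setting}

In this section we explain how theta-bundles pass through certain birational maps, and we recall the maps that we need.

\subsection{Transport along a link}

By a \emph{link} we mean a diagram $X\xleftarrow{\,g\,}Z\xrightarrow{\,\pi\,}X'$ of smooth projective threefolds, where $g$ blows up a smooth connected curve $\Gamma$ and $\pi$ blows up a smooth curve $\Gamma'$. The exceptional divisors are denoted by $D$ and $D'=\sum D'_j$, and $f$ is a fibre of $D\to\Gamma$.

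\begin{proposition}\label{prop:link}
Let $F$ be a theta-bundle on $X$, let $\Lambda\subset F|_\Gamma$ be a line subbundle, and put $e=\deg(\Lambda^*\otimes Q)$. Assume that $F^\Lambda$ is $\pi$-balanced. Then $F'=\pi_*F^\Lambda$ is a theta-bundle, and for every divisor $H$ on $X'$
\begin{equation}\label{eq:charge}
\Delta(F')\cdot H=\Big(g^*\Delta(F)+\frac e2f-\frac14D^2\Big)\cdot\pi^*H-\frac14H\cdot\Gamma' .
\end{equation}
Moreover, for a fixed norm on curve classes, $|\delta(F')-\delta(F)|$ is at most $\|\Delta(F)\|+|e|+1$ times a constant which depends only on the numerical invariants of the link.
\end{proposition}

\begin{proof}
By proposition \ref{prop:hecke} applied to $\pi$, we have $F^\Lambda=(F')^{\Lambda'}$ for some $\Lambda'\subset F'|_{\Gamma'}$, and $F'$ is a theta-bundle. Part (2) of that proposition gives two expressions for $\Delta(F^\Lambda)$. Intersecting them with $\pi^*H$ yields \eqref{eq:charge}. Intersecting with $D'_j$ shows that the degrees attached to $\Lambda'$ are
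\begin{equation}\label{eq:eprime}
e'_j=-2\Big(g^*\Delta(F)+\frac e2f-\frac14D^2\Big)\cdot D'_j-\frac12(D'_j)^3 .
\end{equation}
For a line bundle of degree $e$ on a curve of genus $\gamma$, both $h^0$ and $|\chi|$ are at most $|e|+\gamma+1$. The estimate now follows from part (3), applied once to $g$ and once to $\pi$.
\end{proof}

\subsection{From $\PP^1\times\PP^1\times\PP^1$ to $\PP^3$}\label{sec:link1}

Let $P=\PP^1\times\PP^1\times\PP^1$, with hyperplane classes $h_1,h_2,h_3$, and let $T\subset P$ be the small diagonal. A \emph{line of the $i$-th kind} is a fibre of the projection which forgets the $i$-th factor.

View $\PP^3$ as the space of $2\times2$ matrices $A$, and fix pairwise independent vectors $w_1,w_2,w_3\in\CC^2$. The map $A\mapsto([Aw_1],[Aw_2],[Aw_3])$ is resolved by a link
\[
P\xleftarrow{\,g\,}Z\xrightarrow{\,\pi\,}\PP^3,
\]
where $g$ blows up $T$ and $\pi$ blows up the three skew lines $\{Aw_i=0\}$. Here $Z$ is the Fano threefold no.~4-6 of \cite{MM}.

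The fibres of $D'_i$ are the strict transforms of the lines of the $i$-th kind which meet $T$. We have $\pi^*\CO(1)=h_1+h_2+h_3-D$ and $D^3=-4$. The divisor $D$ maps isomorphically onto the smooth quadric $\Sigma=\{\det A=0\}$. Its fibres $f_t$, for $t\in T$, become the lines of one ruling of $\Sigma$, which we also denote by $f_t$.

\subsection{From $\PP^3$ to $Y_5$ and $Y_4$}\label{sec:link2}

Projection of $Y_5$ from a general conic, or of $Y_4$ from a general line, gives a link
\[
\PP^3\xleftarrow{\,g\,}Z\xrightarrow{\,\pi\,}Y_d
\]
(nos.~2-22 and 2-19 of \cite{MM}; see also \cite{IP}). The curve $\Gamma\subset\PP^3$ lies on a smooth quadric. It is a rational quartic of bidegree $(1,3)$ if $d=5$, and a quintic of genus $2$ and bidegree $(2,3)$ if $d=4$. The curves contracted by $\pi$ are the strict transforms of the lines in the trisecant ruling of that quadric, and $\pi^*\CO(1)=g^*\CO(3)(-D)$.

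After a change of coordinates we assume that \emph{this quadric is $\Sigma$ and the trisecants are the lines $f_t$}. This special position will give us control of splitting types.

\section{A family of monads}\label{sec:monads}

In \ref{sec:construction} we construct theta-bundles on $P$. In \ref{sec:lines} we find their jumping lines, which serve both to count parameters and to cross the first link.

\subsection{The construction}\label{sec:construction}

Indices are read modulo $3$. Put $(\lambda_1,\lambda_2,\lambda_3)=(1,1,-2)$ and $(\mu_1,\mu_2,\mu_3)=(0,1,-1)$, so that $\lambda_i=\mu_i-\mu_{i-1}\neq0$.

\begin{definition}
Let $A_1,A_2,A_3$ be line bundles on a scheme of finite type. A \emph{datum} consists of pairs of sections $x_i,y_i\in H^0(A_i)$ without common zeros, for $i=1,2,3$, and of any section $\varphi\in H^0(A_1\otimes A_2\otimes A_3)$.
\end{definition}

Set $V=\bigoplus A_i$, $W=\bigoplus A_{i+1}\otimes A_{i+2}$ and $y=y_1y_2y_3$. A datum defines maps $M:V\to W$, $u,v:\CO\to W$ and $\Phi:V^*\to W$ by
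\[
M=\begin{pmatrix}0&x_3&x_2\\x_3&0&x_1\\x_2&x_1&0\end{pmatrix},\qquad
u=\begin{pmatrix}\lambda_1y_2y_3\\\lambda_2y_3y_1\\\lambda_3y_1y_2\end{pmatrix},\qquad
v=\begin{pmatrix}y_2x_3\\y_3x_1\\y_1x_2\end{pmatrix},
\]
\[
\Phi=\begin{pmatrix}\varphi+\mu_1y&0&\lambda_1y_2y_3^2\\ \lambda_2y_3y_1^2&\varphi+\mu_2y&0\\0&\lambda_3y_1y_2^2&\varphi+\mu_3y\end{pmatrix}.
\]
These formulas are preserved by cyclic permutation of all indices. Consider
\begin{equation}\label{eq:monad}
0\to W^*\xrightarrow{\ \alpha\ }V\oplus\CO\oplus\CO\oplus V^*\xrightarrow{\ \beta\ }W\to0,
\end{equation}
where $\beta=(M,u,v,\Phi)$ and $\alpha(w)=(\Phi^{T}w,\ v^{T}w,\ -u^{T}w,\ -Mw)$.

\begin{lemma}\label{lem:Muv}
At a point where some $x_i$ is nonzero, the equations $Mw=0$ and $u^Tw=v^Tw=0$ imply $w=0$.
\end{lemma}

\begin{proof}
We have $\det M=2x_1x_2x_3$, so by cyclic symmetry two cases remain. If $x_1=0$ and $x_2x_3\ne0$, then $\ker M$ is spanned by $w=(0,x_2,-x_3)$, and $v^Tw=-y_1x_2x_3\ne0$. If $x_1=x_2=0$ and $x_3\ne0$, then $\ker M$ is spanned by $w=(0,0,1)$, and $u^Tw=\lambda_3y_1y_2\ne0$.
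\end{proof}

\begin{proposition}\label{prop:monad}
For every datum, \eqref{eq:monad} is a monad. Its cohomology $E$ is a rank $2$ vector bundle with trivial determinant.
\end{proposition}

\begin{proof}
The matrix $\beta\alpha=M\Phi^T-\Phi M+uv^T-vu^T$ is skew-symmetric. Its $(1,2)$ entry is
\[
x_3(\varphi+\mu_2y)-x_3(\varphi+\mu_1y)-\lambda_1x_1y_2y_3^2+\lambda_1x_1y_2y_3^2-\lambda_2x_3y=0 .
\]
The other entries vanish by cyclic symmetry.

At a given point, $\beta$ is surjective if and only if $\alpha$ is injective. By lemma \ref{lem:Muv} it suffices to check this where $x_1=x_2=x_3=0$. There we trivialize $A_i$ by $y_i$, and $\alpha(w)=0$ reads
\[
\varphi w_1+w_2=0,\quad(\varphi+1)w_2-2w_3=0,\quad w_1+(\varphi-1)w_3=0,\quad w_1+w_2-2w_3=0 .
\]
The second and fourth equations give $w_1=\varphi w_2$ and $w_3=\frac12(\varphi+1)w_2$. If $w\ne0$, the first equation gives $\varphi^2=-1$, and then the third gives $\varphi=1$. This is impossible.
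\end{proof}

From now on we work on $P$ with $A_i=\CO(a_ih_i)$ and $a_i\ge1$. The data form a nonempty open subset $\mathcal D(a_1,a_2,a_3)$ of a vector space.

\begin{lemma}\label{lem:basic}
Let $E$ be the bundle of any datum in $\mathcal D(a_1,a_2,a_3)$. Then:
\begin{enumerate}
\item $E(-1,-1,-1)$ is a theta-bundle;
\item $c_2(E)=2\sum a_ia_{i+1}h_ih_{i+1}$;
\item $h^1(\End E)\le Ca_1a_2a_3$, and $h^0(\End E|_S)\le Ca_2a_3$ for $S=\{\mathrm{pt}\}\times\PP^1\times\PP^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the $14$ line bundles in \eqref{eq:monad} has degree $0$ on some factor of $P$, so it becomes acyclic after twisting by $\CO(-1,-1,-1)$. This proves (1). For (2), the monad gives $\mathrm{ch}_2(E)=\sum A_i^2-\sum(A_i+A_{i+1})^2$, and $A_i^2=0$.

For (3), the bundle $\End E\cong E\otimes E$ is quasi-isomorphic to the tensor square of the monad. This square consists of $14^2$ line bundles $\CO(k_1a_1,k_2a_2,k_3a_3)$ with $|k_i|\le2$. Each has total cohomology of dimension at most $27a_1a_2a_3$ on $P$, and at most $9a_2a_3$ on $S$.
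\end{proof}

\subsection{Jumping lines}\label{sec:lines}

We treat lines $\ell=\PP^1\times\{s\}$ of the first kind, where $s\in\PP^1\times\PP^1$. The other two kinds are handled in the same way, after permuting indices cyclically.

Fix the $x_i,y_i$, and assume that $x_1$ has simple roots $r_1,\dots,r_{a_1}$. We trivialize $A_1$ at these roots by $y_1$, so that $\varphi(r_j,-)$ is a section of $\CO(a_2,a_3)$. Put $U=\{x_2x_3\ne0\}\subset\PP^1\times\PP^1$.

\begin{proposition}\label{prop:lines}
\begin{enumerate}
\item If exactly one of $x_2,x_3$ vanishes at $s$, then $E|_\ell$ is trivial.
\item There are sections $\kappa_1,\dots,\kappa_{a_1}$ of $\CO(a_2,a_3)$ over $U$, independent of $\varphi$, such that for $s\in U$ the order of jump of $E$ on $\ell$ is
\[
\#\{j:\ \varphi(r_j,s)=\kappa_j(s)\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $M(-x_1,x_2,x_3)^T=(2x_2x_3,0,0)^T$. So $\big((-x_1,x_2,x_3),0,0,0\big)$ is a nowhere vanishing section of $\ker\beta|_\ell$. By lemma \ref{lem:Muv} it does not lie in the image of $\alpha$ at any point. Hence $E|_\ell$ has a nowhere vanishing section and is trivial.

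(2) Consider the regular function $\theta=\lambda_2y_3/x_3-\lambda_3y_2/x_2$ on $U$, and put $z=u+\theta v$. Modulo $x_1$ we have
\[
\mathrm{adj}(M)\equiv\begin{pmatrix}0&0&0\\0&-x_2^2&x_2x_3\\0&x_2x_3&-x_3^2\end{pmatrix},\qquad
x_2z_2-x_3z_3\equiv y_1(\lambda_2x_2y_3-\lambda_3x_3y_2-\theta x_2x_3)=0 .
\]
So $x_1$ divides $\mathrm{adj}(M)z$, and $\xi=-M^{-1}z$ is a regular section of $V$ on $\PP^1\times U$. The section $\sigma=(\xi,1,\theta,0)$ of $\ker\beta$ does not depend on $\varphi$. Let $\bar\sigma$ be the induced section of $E|_\ell$.

On the zero scheme of $\bar\sigma$ we have $\sigma=\alpha(w)$ for some $w$, so that $v^Tw=1$ and $Mw=0$. These equations imply $\det M=0$. Therefore the zero scheme is contained in the reduced scheme $\{r_1,\dots,r_{a_1}\}$.

Over $\{r_j\}\times U$ there is a unique section $w$ of $W^*$ with $Mw=0$ and $v^Tw=1$, by the proof of lemma \ref{lem:Muv}. Multiplying $M\xi+u+\theta v=0$ by $w^T$ gives $-u^Tw=\theta$. Hence
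\[
\sigma-\alpha(w)=(\xi-\Phi^Tw,0,0,0).
\]
This lies in $\ker\beta$, so $\xi-\Phi^Tw$ is killed by $M$ and is a multiple of $w$. Since $\Phi-\varphi\cdot\mathrm{Id}$ does not involve $\varphi$, we get $\xi-\Phi^Tw=(\kappa_j-\varphi)w$ with $\kappa_j$ independent of $\varphi$.

Thus $\bar\sigma$ vanishes, simply, at exactly those $r_j$ where $\varphi=\kappa_j$. If there are $k$ of them, then $E|_\ell$ is an extension of $\CO(-k)$ by $\CO(k)$, and this extension splits.
\end{proof}

\begin{corollary}\label{cor:diagonal}
Assume that $x_1,x_2,x_3$, regarded as forms on one $\PP^1$, have simple and pairwise distinct roots. Then for general $\varphi$ the following holds:
\begin{itemize}
\item[$(*)$] $E$ has order of jump at most $1$ on every line, of any of the three kinds, which meets $T$, and it is trivial on all but finitely many of them.
\end{itemize}
\end{corollary}

\begin{proof}
It suffices to consider the lines $\PP^1\times\{(t,t)\}$. If $(t,t)\notin U$, part (1) of the proposition applies. If $(t,t)\in U$, the values $\varphi(r_j,t,t)$ are independent linear functions of $\varphi$. So by part (2), order of jump at least $k$ is a condition of codimension at least $k$ on $\varphi$. As $t$ moves in a curve, the claim follows.
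\end{proof}

\section{The local dimension along the family}\label{sec:dimension}

The space $\mathcal D(a_1,a_2,a_3)$ is irreducible. By (D1), the function $\delta(E)$ takes its minimal value on a dense open subset of it. We denote this value by $\delta(a_1,a_2,a_3)$. We first bound it from below, and then bound its increments.

\begin{proposition}\label{prop:lower}
We have $\delta(a_1,a_2,a_3)\ge a_1\big((a_2+1)(a_3+1)-1\big)-4\ge a_1a_2a_3-4$.
\end{proposition}

\begin{proof}
Fix general $x_i,y_i$, and write $E_\varphi$ for the bundle given by $\varphi$. We apply (D2) to the morphism $H^0(\CO(a_1,a_2,a_3))\to\Bun(P)$ at a general $\varphi$.

By proposition \ref{prop:lines}, $E_\varphi$ is trivial on the general line of each kind. An endomorphism vanishing at one point of such a line vanishes along all of it. Moving successively in the three directions, we see that an endomorphism vanishing at a general point of $P$ is zero. Thus $h^0(\End E_\varphi)\le4$.

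Let $J\subsetneq U$ be the closed set of jumping lines of the first kind, and suppose that $E_{\varphi'}\cong E_\varphi$. By proposition \ref{prop:lines}, each $\varphi'(r_j,-)-\kappa_j$ is a nonzero rational section of $\CO(a_2,a_3)$ whose divisor is supported on $J\cup\{x_2x_3=0\}$. There are countably many such divisors, and each determines the section up to a scalar. Moreover, the sections $\varphi'(r_j,-)$ determine $\varphi'$ modulo $x_1$.

Hence the constructible set of all such $\varphi'$ has dimension at most $a_1+(a_2+1)(a_3+1)$. The fibre of our morphism has dimension at most $4$ more than this. Subtracting from $(a_1+1)(a_2+1)(a_3+1)$ gives the result.
\end{proof}

\begin{proposition}\label{prop:step}
For all $a,m\ge1$ we have
\[
\delta(1,m,m)\le Cm^2,\qquad\delta(a+1,m,m)\le\delta(a,m,m)+Cm^2 .
\]
\end{proposition}

\begin{proof}
The first inequality follows from lemma \ref{lem:basic}(3).

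For the second, let $\mathcal R\to\mathbb A^1$ be the blow-up of $\PP^1\times\mathbb A^1$ at a point over $0$. Its central fibre is a nodal curve $R'\cup R''$, where $R''$ is the exceptional curve. The line bundle $A_1=\CO(a+1)(-R'')$ has degree $a$ on $R'$, degree $1$ on $R''$, and degree $a+1$ on the other fibres. Put $S=\PP^1\times\PP^1$, $A_2=\CO_S(m,0)$ and $A_3=\CO_S(0,m)$.

Choose a datum on $R'\times S$ whose bundle $E'$ satisfies $\delta(E')=\delta(a,m,m)$. Extend $x_1,y_1$ over $R''$ by two independent linear forms with the required values at the node. Extend $\varphi$ over $R''\times S$ in any way. Since $A_1$ has no $H^1$ on any fibre, these sections extend further to $\mathcal R\times S$. Over a neighbourhood of $0\in\mathbb A^1$ they form a datum, so proposition \ref{prop:monad} gives a family of bundles $E_b$. For general $b$, (D1) yields
\[
\delta(a+1,m,m)\le\delta(E_b)\le\delta(E_0),
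\]
where the last number is computed on the reducible threefold $(R'\cup R'')\times S$.

A bundle on this threefold is a pair of bundles on its two components, together with an isomorphism between their restrictions to the double surface $S$. Let $E''$ be the restriction of $E_0$ to $R''\times S$. Applying (D2) to the morphism which forgets the isomorphism, we obtain
\[
\delta(E_0)\le\delta(E')+\delta(E'')+h^0(\End E'|_S).
\]
The bundle $E''$ comes from a datum in $\mathcal D(1,m,m)$. So the last two terms are at most $Cm^2$ by lemma \ref{lem:basic}(3).
\end{proof}

\begin{theorem}\label{thm:values}
For all $m\ge1$ and $0\le N\le m^3$ there is $a\in\{1,\dots,m\}$ with
\[
|\delta(a,m,m)-N|\le Cm^2 .
\]
\end{theorem}

\begin{proof}
Take the least $a\ge1$ with $\delta(a,m,m)\ge N-4$. By proposition \ref{prop:lower} we have $a\le m$. By proposition \ref{prop:step} and the minimality of $a$, we have $\delta(a,m,m)\le N+Cm^2$.
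\end{proof}

\section{Instantons}\label{sec:instantons}

We now move the bundles of section \ref{sec:monads} through the links of section \ref{sec:setting}. At each link the point is to choose $\Lambda$ so that $F^\Lambda$ is balanced on \emph{every} contracted curve. We use the same letters $\Lambda$ and $Q$ for a subbundle and its quotient in any twist of a given bundle.

\subsection{Instantons on $\PP^3$}

\begin{proposition}\label{prop:P3}
Let $1\le a\le m$ and $n\ge6m^2+9m+1$. There is an instanton $E_1$ of charge $n$ on $\PP^3$ such that:
\begin{enumerate}
\item $|\delta(E_1)-\delta(a,m,m)|\le Cn$;
\item the order of jump of $E_1$ on $f_t$ is at most $2$ for all $t$, and at most $1$ for all but finitely many $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose general $x_i,y_i$ of degrees $(a,m,m)$, and then a general $\varphi$. The resulting bundle $E$ satisfies $(*)$ and $\delta(E)=\delta(a,m,m)$. Put
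\[
F=E(-1,-1,-1),\qquad k=n+1-2(2am+m^2).
\]
Then $k\ge9m+2$. Lemma \ref{lem:sub} applies to $E|_T$ with $b=3(a+2m)\le9m$, and gives a line subbundle $\Lambda\subset E|_T$ of degree $-k$. Only finitely many jumping lines $\ell$ meet $T$, and on each of them $E|_\ell=\CO(1)\oplus\CO(-1)$. By the surjectivity in the lemma, we may assume that $\Lambda$ differs from the subbundle $\CO(1)$ at each of the points $\ell\cap T$.

Let $\ell$ be a line of any kind through $t\in T$, with strict transform $\tilde\ell$. It meets $D$ transversally in one point, so
\[
F^\Lambda|_{\tilde\ell}\cong\ker(E|_\ell\to Q_t).
\]
This bundle has degree $-1$. It contains no $\CO(1)$, either because $E|_\ell$ is trivial or by the choice of $\Lambda$. Hence it is $\CO\oplus\CO(-1)$, and $F^\Lambda$ is $\pi$-balanced.

By proposition \ref{prop:link}, $\pi_*F^\Lambda$ is a theta-bundle, which we write as $E_1(-2)$. We have $e=2k$, $f\cdot\pi^*\CO(1)=1$ and $D^2\cdot\pi^*\CO(1)=-3+4=1$. So \eqref{eq:charge} gives
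\[
c_2(E_1)=2(2am+m^2)+k-\tfrac14-\tfrac34=n .
\]
By lemma \ref{lem:stable}, $E_1$ is an instanton. Statement (1) is the estimate of proposition \ref{prop:link}.

For (2), recall from the proof of proposition \ref{prop:hecke} that $\pi^*(E_1(-2))$ is the kernel of the map from $F^\Lambda$ to its quotient of fibre degree $-1$ on $D'$. The curve $f_t$ is not contained in $D'$, so
\[
E_1(-2)|_{f_t}\subset F^\Lambda|_{f_t}=\CO\oplus\CO(-1).
\]
Hence the order of jump is at most $2$.

Suppose that it equals $2$, so that the summand $\CO$ lies in $E_1(-2)|_{f_t}$. Let $\ell$ be the line of the first kind through $t$. At the point $f_t\cap\tilde\ell$, the subbundles $\CO\subset F^\Lambda|_{f_t}$ and $\CO\subset F^\Lambda|_{\tilde\ell}$ then have the same fibre. The first of them is killed by the surjection in \eqref{eq:hecke}. So the second is killed too, and it lies in $F|_\ell=E|_\ell(-1)$. This means that $\ell$ is a jumping line. By $(*)$ this happens for only finitely many $t$.
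\end{proof}

\subsection{Instantons on $Y_5$ and $Y_4$}

\begin{proposition}\label{prop:Y}
Let $d\in\{4,5\}$. Let $E_1$ be an instanton of charge $n_1$ on $\PP^3$ with property (2) of proposition \ref{prop:P3}. For every $n\ge8n_1+5$ there is an instanton $E_2$ of charge $n$ on $Y_d$ with $|\delta(E_2)-\delta(E_1)|\le Cn$.
\end{proposition}

\begin{proof}
We use the link of section \ref{sec:link2}. Put $F=E_1(-2)$ and $k=n-3n_1+6-d$, so that $k\ge5n_1+6$. The bundle $E_1$ is the cohomology of a monad $\CO(-1)^{n_1}\to\CO^{2n_1+2}\to\CO(1)^{n_1}$ (see \cite{OSS}). Hence lemma \ref{lem:sub} applies to $E_1|_\Gamma$, with $b=n_1\deg\Gamma\le5n_1$, and to any line bundle $L$ of degree $k$. Let $\sigma\in H^0(E_1|_\Gamma\otimes L)$ be general, and let $\Lambda\cong L^*$ be the corresponding subbundle.

First we show that $F^\Lambda$ is $\pi$-balanced. Let $\Xi_t=f_t\cap\Gamma$, a possibly nonreduced scheme of length $3$. On the strict transform of $f_t$, the bundle $F^\Lambda$ is
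\[
\ker\big(E_1|_{f_t}\to Q|_{\Xi_t}\big)\otimes\CO(1).
\]
It has degree $-1$. It differs from $\CO\oplus\CO(-1)$ exactly when there is a nonzero $s\in H^0(E_1|_{f_t})$ with
\begin{equation}\label{eq:bad}
s\wedge\sigma=0\quad\text{on }\Xi_t .
\end{equation}
By lemma \ref{lem:sub}, $\sigma|_{\Xi_t}$ can be prescribed arbitrarily. For fixed $t$, we bound the codimension of the set of $\sigma$ for which such an $s$ exists, according to the order of jump $j$ on $f_t$.
\begin{itemize}
\item If $j\le1$, then $[s]$ varies in a $\PP^1$. When $s$ has no zero on $\Xi_t$, equation \eqref{eq:bad} imposes three linear conditions on $\sigma$. The remaining $[s]$ are finitely many and have a single simple zero, and for them it imposes two conditions. So the codimension is at least $2$.
\item If $j=2$, then $s$ is a section of $\CO(2)\subset E_1|_{f_t}$, and it cannot vanish on all of $\Xi_t$. So \eqref{eq:bad} forces $\sigma$ to lie in $\CO(2)$ at some point of $\Xi_t$. The codimension is at least $1$.
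\end{itemize}
Since $t$ moves in a curve and $j=2$ occurs only finitely often, a general $\sigma$ avoids all of these sets.

By proposition \ref{prop:link}, $\pi_*F^\Lambda$ is a theta-bundle, which we write as $E_2(-1)$. Let $\gamma$ be the genus of $\Gamma$. We have $e=2k$, $f\cdot\pi^*\CO(1)=1$ and $D^2\cdot\pi^*\CO(1)=\deg\Gamma+2\gamma-2$. So \eqref{eq:charge} shows that the charge of $E_2$ is
\[
3n_1+k-\tfrac14(\deg\Gamma+2\gamma-2+\deg\Gamma')=3n_1+k-(6-d)=n .
\]
The bound on $\delta(E_2)$ is again the estimate of proposition \ref{prop:link}.

It remains to prove stability, that is, $H^0(E_2)=0$. By the projection formula,
\[
H^0(E_2)=H^0\big(F^\Lambda\otimes g^*\CO(3)(-D)\big).
\]
This is the space of sections of $E_1(1)$ whose restriction to $\Gamma$ lies in $L^*(1)$. As $k>\deg\Gamma$, such a section vanishes on $\Gamma$. Since $\Gamma$ is not a line, the section is zero by lemma \ref{lem:stable}.
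\end{proof}

\subsection{The components of $\MI_n$}

\begin{theorem}\label{thm:main}
Let $X$ be $Y_5$, $Y_4$ or $\PP^3$. For every $n\ge144$ and every integer $N$ with $0\le N\le\lfloor\sqrt n/12\rfloor^3$, the space $\MI_n(X)$ has an irreducible component $\mathcal M$ with $|\dim\mathcal M-N|\le Cn$.
\end{theorem}

\begin{proof}
Put $m=\lfloor\sqrt n/12\rfloor$, and choose $a$ by theorem \ref{thm:values}. Note that $6m^2+9m+1\le16m^2\le n$.

If $X=\PP^3$, apply proposition \ref{prop:P3} with charge $n$. If $X=Y_d$, apply it with charge $n_1=16m^2$, and then apply proposition \ref{prop:Y}. This is allowed because $8n_1+5\le144m^2\le n$.

In both cases we obtain an instanton $E$ of charge $n$ on $X$ with $|\delta(E)-N|\le Cn$. By (D3), a component of maximal dimension through $[E]$ has the required property.
\end{proof}

\begin{corollary}\label{cor:main}
There is $c>0$ such that, for all large $n$, the space $\MI_n(X)$ has dimension at least $cn^{3/2}$, and has at least $c\sqrt n$ irreducible components whose dimensions are pairwise different and larger than $8n$.
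\end{corollary}

\begin{proof}
We may assume that the constant $C$ of theorem \ref{thm:main} is an integer greater than $4$. Apply the theorem to the positive multiples $N$ of $3Cn$ in the allowed range. The intervals $[N-Cn,N+Cn]$ are pairwise disjoint and lie above $8n$. Their number is of order $\sqrt n$, and the largest $N$ is of order $n^{3/2}$.
\end{proof}

\section{An example: a large component on $\PP^3$}\label{sec:example}

Because our result on $\PP^3$ conflicts with \cite{JV,Tik1,Tik2}, we give one instance with all constants explicit. It uses propositions \ref{prop:hecke}, \ref{prop:monad}, \ref{prop:lines} and \ref{prop:lower} and the first link. It does not use the degeneration of proposition \ref{prop:step}.

Take $a=m=48$ and $n=14257$ in the proof of proposition \ref{prop:P3}, so that $k=434$. Proposition \ref{prop:lower} gives $\delta(E)\ge48(49^2-1)-4=115196$. By proposition \ref{prop:hecke}(3) applied to $g$,
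\[
\delta(F^\Lambda)\ge\delta(E)+2k+1\ge116065 .
\]
We have $D'_1=h_2+h_3-D$ and $(D'_1)^3=-2$, and similarly for $D'_2$ and $D'_3$. So \eqref{eq:eprime} gives $e'_j=2-2k-8m^2<0$. By proposition \ref{prop:hecke}(3) applied to $\pi$, it follows that $\delta(E_1)\ge\delta(F^\Lambda)$. Hence
\[
\dim\MI_{14257}(\PP^3)\ge116066>114053=8\cdot14257-3 .
\]

\end{document}
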